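\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[A short proof of Gibbs measure invariance for 2D NLS]{A short proof of global strong solvability and Gibbs measure invariance for two-dimensional nonlinear Schr\"odinger equations}
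\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35R60, 60B20}
\keywords{Nonlinear Schr\"odinger equation, Gibbs measure, Galerkin approximation, pathwise uniqueness.}

\begin{abstract}
Deng, Nahmod and Yue proved that the Galerkin approximations of the defocusing Wick ordered nonlinear Schr\"odinger equation on $\T^2$, of any odd degree, converge almost surely to a global flow preserving the Gibbs measure. We give a short proof of this theorem. It consists of an $L^2$ stability estimate around a stationary weak solution, and it requires no local well-posedness theory. It also shows that a weak solution whose marginals are dominated by the Gibbs measure is determined by its initial value.
\end{abstract}

\maketitle

\section{Introduction}
Let $r\geq1$ be an integer. The subject of this paper is the equation
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=F(u),\qquad u(0)=\phi,
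\end{equation}
on $\T^2=(\R/2\pi\Z)^2$, where $F(u)$ is the Wick ordering of $|u|^{2r}u$ and $\phi$ is drawn from the Gibbs measure. Bourgain \cite{B96} for $r=1$, and Deng, Nahmod and Yue \cite{DNY} for every $r$, showed that the finite dimensional truncations of \eqref{nls} converge almost surely to a measure preserving flow.

We prove the main theorem of \cite{DNY} in full by a different method. There is no ansatz for the solution, no induction on frequency scales, no Fourier restriction space and no passage from local to global solutions. Beyond standard facts about Gaussian polynomials and weak convergence, we quote two results: the $L^4$ Strichartz estimate on $\T^2$ and the noncommutative Khintchine inequality.

\subsection{Setup and the main results}
\subsubsection{Wick powers and the Gibbs measure}
We normalize $\T^2$ to have measure one and write $\phi_k$ for the Fourier coefficients of $\phi\in\cV:=\mathcal D'(\T^2)$. Put $\jb{k}=(1+|k|^2)^{1/2}$ and $H^{0-}=\bigcap_{\varepsilon>0}H^{-\varepsilon}(\T^2)$. Let $\rho$ be the law of
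\[
\sum_{k\in\Z^2}\frac{g_k}{\jb{k}}e^{ik\cdot x},
\]
where the $g_k$ are independent standard complex Gaussians with $\E|g_k|^2=1$. Let $\Pi_N$ be the projection to frequencies in $D_N=\{k:\jb{k}\leq N\}$, let $\cV_N$ be its range, and let $\sigma_N=\sum_{k\in D_N}\jb{k}^{-2}\lesssim\log(2+N)$. These objects depend only on $\lfloor N^2\rfloor$. So we lose nothing by assuming that every frequency cutoff is the square root of an integer.

The Wick powers are
\begin{equation}\label{hermite}
W_N^{a,b}(\phi)=H_{a,b}(\Pi_N\phi;\sigma_N),\qquad
H_{a,b}(z;\sigma)=\sum_{j=0}^{\min(a,b)}(-\sigma)^jj!\binom aj\binom bj z^{a-j}\bar z^{\,b-j}.
\end{equation}
The truncated nonlinearity and potential energy are
\[
F_N=W_N^{r+1,r},\qquad V_N=\frac1{r+1}\int_{\T^2}W_N^{r+1,r+1}\,dx .
\]
(In \cite{DNY}, $W_N^{p,p}$ and $W_N^{p+1,p}$ are called $W_N^{2p}$ and $W_N^{2p+1}$.) The truncated equation is
\begin{equation}\label{trunc}
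(i\partial_t+\Delta)u_N=\Pi_NF_N(u_N),\qquad u_N(0)=\Pi_N\phi .
\end{equation}
It conserves the $L^2$ norm, and therefore has a global flow $\Phi^N_t$ on $\cV_N$. The next statement is classical \cite{Nel,OT}. We recall its proof in Section \ref{sec:wick}.

\begin{prop}\label{nelson}
For $\rho$-almost every $\phi$, $W_N^{a,b}(\phi)$ converges in $H^{0-}$ as $N\to\infty$. If $V=\lim V_N$, then $e^{-V_N}\to e^{-V}$ in $L^p(\rho)$ for all $p<\infty$.
\end{prop}

We say that $F(\phi)$ is \emph{well defined} if $F_N(\phi)$ converges in $H^{0-}$, and we then write $F(\phi)$ for the limit. It is also the limit of $\Pi_NF_N(\phi)$. On the remaining null set we put $F=0$. The Gibbs measure and its truncations are the probability measures
\[
d\mu=Z^{-1}e^{-V}d\rho,\qquad d\mu_N=Z_N^{-1}e^{-V_N}d\rho .
\]

\subsubsection{The main results}
The first result is \cite[Theorem 1.3]{DNY}.

\begin{thm}\label{main}
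There is a Borel set $\Sigma\subset\cV$ of full $\mu$-measure, on which $F$ is well defined, with the following properties.
\begin{enumerate}[(1)]
\item If $\phi\in\Sigma$, the solutions $u_N(t)$ of \eqref{trunc} converge in $H^{0-}$, locally uniformly in $t\in\R$. The limit $u$ is a distributional solution of \eqref{nls}, and $u(t)\in\Sigma$ for all $t$.
\item The maps $\Phi_t:\Sigma\to\Sigma$ given by $\Phi_t\phi=u(t)$ satisfy $\Phi_0=\mathrm{Id}$ and $\Phi_{t+s}=\Phi_t\Phi_s$. Moreover $\mu(\Phi_tE)=\mu(E)$ for all $t$ and all Borel sets $E\subset\Sigma$.
\end{enumerate}
\end{thm}

We deduce it from a result on weak solutions. Write $S(t)=e^{it\Delta}$.

\begin{df}\label{dominated}
A random variable $U$ with values in $C(\R;H^{-4})$, on any probability space, is a \emph{dominated solution} if
\begin{enumerate}[(i)]
\item there is a constant $C_U$ such that $\Pb(U(t)\in E)\leq C_U\mu(E)$ for all $t$ and all Borel sets $E$;
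\item almost surely, $U(t)=S(t)U(0)-i\int_0^tS(t-s)F(U(s))\,ds$ for all $t$.
\end{enumerate}
\end{df}

By (i) and Lemma \ref{wicklem} below, $F(U)\in L^1_{\mathrm{loc}}(\R;H^{-1})$ almost surely, so (ii) makes sense. A standard compactness argument gives a dominated solution with all marginals equal to $\mu$; see Lemma \ref{exist}.

\begin{thm}\label{compare}
Let $U$ be a dominated solution. Almost surely, the following hold for every $T>0$.
\begin{enumerate}[(1)]
\item $F(U(t))$ is well defined for all $t$. For every $\varepsilon>0$ we have $\Pi_NU\to U$ and $F_N(U)\to F(U)$ in $C([-T,T];H^{-\varepsilon})$.
\item For all sufficiently large $N$,
\begin{equation}\label{rate}
\sup_{|s|,|t|\leq T}\big\|\Phi_t^N\Pi_NU(s)-\Pi_NU(s+t)\big\|_{L^2}\leq 2N^{-1/6}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
The case $s=0$ of \eqref{rate} shows that every dominated solution is almost surely given by $U(t)=\Phi_tU(0)$. The uniformity in $s$ is what produces an invariant set $\Sigma$ and the group law.
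\end{rem}

\begin{rem}
The proof in \cite{DNY} gives information beyond Theorem \ref{main} that ours does not. It describes the structure of the solution, and it gives a rate close to $N^{-1}$ for the quantity in \eqref{rate}. Its local theory also makes no use of an invariant measure, whereas our argument depends on one. We do not treat the alternative truncations mentioned in a remark in \cite{DNY}.
\end{rem}

\subsection{A review of earlier work}
The study of Gibbs measures for Schr\"odinger equations began with Lebowitz, Rose and Speer \cite{LRS}. Two approaches to the dynamics are relevant here.

\subsubsection{Proofs through a local theory}
In Bourgain's scheme \cite{B94,B96} one first solves the equation for a short time, and then uses invariance of the truncated measures to iterate. For $r=1$ the local solution is, after a change of phase, a free wave plus a smoother remainder. For $r\geq2$ this remainder is too rough. Building on an idea of Bringmann \cite{Br}, Deng, Nahmod and Yue \cite{DNY} replace the free wave by its image under random averaging operators, which they estimate together with the remainder by induction on frequency. Their theory of random tensors \cite{DNY22} extends the local result to the probabilistically subcritical range. Oh and Wang \cite{OW} use random tensor estimates to revisit the case $r=1$. Recent results on the disc \cite{FW} and for fractional dispersion \cite{WYZZ} also go through a structured local theory.

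\subsubsection{Proofs that start from invariance}
Compactness \cite{AC,BTT} gives weak solutions with marginals $\mu$, but not their uniqueness. For \eqref{nls} this was carried out by Oh and Thomann \cite{OT}.

The closest precedent for our method is the work of Bourgain and Bulut \cite{BB1,BB2} on radial solutions in a ball. They obtain a priori bounds for the truncated solutions from invariance, and then compare two truncations on a sequence of short intervals. Sun and Tzvetkov \cite{ST} apply this argument to fractional equations. In these convergence results the Gibbs measure lives on functions of positive regularity and there is no Wick ordering. It is also pointed out in \cite{ST} that the argument leaves the group law open.

The use of stationarity to bound Duhamel remainders appears in the work of Lukkarinen and Spohn \cite{LS} on kinetic limits. Condition (i) in Definition \ref{dominated} is borrowed from the DiPerna--Lions theory of flows; see \cite{AF}. Nam, Zhu and Zhu \cite{NZZ} prove uniqueness under such a condition for renormalized Hartree equations.

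\subsection{The difficulties and our strategy}
We compare $v=\Pi_NU$ with the solution $u$ of \eqref{trunc} that has the same initial value. By invariance, both are bounded in $L^\infty$ by a power of $\log N$. A direct $L^2$ estimate of $u-v$ fails for two reasons. First, the error $\Pi_N(F-F_N)(U)$ in the equation for $v$ is not small in $L^2$ at a fixed time. Second, Gronwall's inequality loses $\exp((\log N)^C)$, which exceeds every power of $N$.

\subsubsection{Free evolution on short intervals}
The starting point is that invariance bounds the nonlinearity by $(\log N)^C$ in the stronger norm
\begin{equation}\label{star}
\|f\|_*=\sup_{t\in\R}\|S(t)f\|_{L^\infty(\T^2)},
\end{equation}
which is preserved by $S(t)$. Hence on an interval $[t,t+h]$ the function $v$ differs from a free wave by at most $h(\log N)^C$, \emph{uniformly in space}. The law of this free wave is dominated by a power of a Gaussian measure. So any gain from time oscillation that holds for Gaussian free waves can be transferred to $U$, on intervals short enough for the approximation to be good.

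With intervals of length $N^{-1/4}$, this shows that the Duhamel integral of the error has size $N^{-1/4}$, up to logarithms. Any power of $N$ would do. Indeed, the $L^\infty$ bounds reduce all terms nonlinear in $u-v$ to $|u-v|^2$, and for that term the $L^4$ Strichartz estimate loses only $N^\varepsilon$. This is why the degree of the nonlinearity plays no role.

\subsubsection{The linearized equation}
For the linear terms we use intervals whose length $h$ is a negative power of $\log N$. The linearization of $F_N$ is
\[
w\longmapsto(r+1)W_N^{r,r}\,w+rW_N^{r+1,r-1}\,\bar w .
\]
The first coefficient is real and does not affect the $L^2$ norm. The second, averaged along free waves, defines a random quadratic form in $w$. We split it at a frequency $K$ that is a large power of $\log N$.

The low frequencies contribute a growth rate $(\log\log N)^C$, which is harmless. The high frequencies give a random matrix of small norm, apart from explicit terms of rank at most two. Those terms are controlled by the inner product of $w$ with $v$. We remove its imaginary part by rotating $u$, and its real part is small by conservation of mass. This last device is familiar from orbital stability \cite{We}, and it replaces the gauge transform and the cancellation of pairings in \cite{DNY}. The total loss is then at most $\exp(C\sqrt{\log N})$, which is smaller than any power of $N$.

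\subsection{Notation and choice of parameters}\label{sec:notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\T^2)$, $(f,g)=\int f\bar g\,dx$, and $\cL=i\partial_t+\Delta$. The cutoff $N$ is the large parameter, and $\Lambda=\lceil\log N\rceil$. Constants may depend on $r$, $T$, $\varepsilon$, $C_U$ and the degrees of the Wick powers. They never depend on frequency cutoffs, on step sizes or on the times considered.

For a random variable $X\geq0$ and a number $\alpha>0$, we write
\[
X\lessapprox\alpha\qquad\text{if}\qquad(\E X^p)^{1/p}\leq(p\Lambda)^C\alpha\quad\text{for all }p\geq2 .
\]
An event has \emph{overwhelming probability} if its complement has probability $O(N^{-m})$ for every $m$. This property is stable under $N^{O(1)}$ intersections. By the Borel--Cantelli lemma, such events almost surely occur for all large $N$. We use the following rules.
\begin{enumerate}[(a)]
\item Bounds $X\lessapprox\alpha$ can be added, integrated in a parameter, and multiplied, by the inequalities of Minkowski and H\"older.
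\item If $X_i\lessapprox\alpha$ uniformly over $N^{O(1)}$ indices $i$, then $\max_iX_i\lessapprox\alpha$. To see this, bound the moment of order $p+\Lambda$ of the maximum by the sum of these moments.
\item A bound that holds under $\rho$ holds under any probability measure whose density is bounded in $L^2(\rho)$, by the Cauchy--Schwarz inequality.
\item If $X$ belongs to the Wiener chaos of order $n$ and takes values in a Hilbert space, then $(\E\|X\|^p)^{1/p}\leq(p-1)^{n/2}(\E\|X\|^2)^{1/2}$ for $p\geq2$. This is hypercontractivity \cite[Chapter 5]{Ja}.
\item If $X\lessapprox\alpha$, then $X\leq\Lambda^{3C+2}\alpha$ with overwhelming probability. This is Markov's inequality with $p=\Lambda^2$.
\end{enumerate}
In Sections \ref{sec:stab} and \ref{sec:reduce}, $T$ is a positive integer and we set
\begin{equation}\label{param}
B=\Lambda^A,\qquad L=B^{2r+1},\qquad h=L^{-2},\qquad K=L^6,\qquad t_j=jh,
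\end{equation}
where the positive integer $A$ will be fixed independently of $N$. Elsewhere $h$ and $K$ are free.

Section \ref{sec:prep} contains the preliminaries and the a priori bounds. In Section \ref{sec:comp} we prove the stability estimate and reduce Theorem \ref{compare} to two bounds for Gaussian free waves, stated as Proposition \ref{multi}. Section \ref{sec:tools} provides the tools for these bounds, and Section \ref{sec:multi} proves them. Theorem \ref{main} is deduced in Section \ref{sec:flow}.

\section{Measures, weak solutions and norms}\label{sec:prep}
The first two subsections recall known material, in the form that we need; compare \cite{OT}.

\subsection{Wick powers and measures}\label{sec:wick}
The Wick product of centered, jointly Gaussian variables is
\begin{equation}\label{wickdef}
{:}\,\xi_1\cdots\xi_n\,{:}\;=\sum_{\pi}(-1)^{|\pi|}\prod_{\{i,j\}\in\pi}\E(\xi_i\xi_j)\prod_{l\text{ unmatched}}\xi_l ,
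\end{equation}
where $\pi$ runs over the partial matchings of $\{1,\dots,n\}$; see \cite[Chapter 3]{Ja}. Given $a,b$ with $n=a+b\geq1$, let $\iota_j=+$ for $j\leq a$ and $\iota_j=-$ for $j>a$. Write $z^+=z$ and $z^-=\bar z$. For $\bk=(k_1,\dots,k_n)\in(\Z^2)^n$ put
\[
\ell(\bk)=\sum_j\iota_jk_j,\qquad q(\bk)=\sum_j\iota_j|k_j|^2,\qquad[\phi]_{\bk}=\;{:}\,\phi_{k_1}^{\iota_1}\cdots\phi_{k_n}^{\iota_n}\,{:}\,.
\]
The covariances here are those of $\rho$, so $[\phi]_{\bk}$ is a fixed polynomial, defined for every $\phi$. Counting matchings in \eqref{wickdef} and comparing with \eqref{hermite} gives the identity
\begin{equation}\label{expand}
W_N^{a,b}(S(t)\phi)=\sum_{\bk\in D_N^n}e^{i\ell(\bk)\cdot x-iq(\bk)t}\,[\phi]_{\bk}.
\end{equation}
The covariance formula for Wick products gives
\begin{equation}\label{isometry}
\E_\rho\Big|\sum_{\bk}c(\bk)[\phi]_{\bk}\Big|^2\leq n!\sum_{\bk}|c(\bk)|^2\prod_j\jb{k_j}^{-2}.
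\end{equation}

\begin{lem}\label{wicklem}
Write $W_N=W_N^{a,b}$, so that $W_0=0$. For $0<\varepsilon<1$, $W_N$ converges in $L^2(\rho;H^{-\varepsilon})$ to a limit $W_\infty$. For $0\leq N\leq M\leq\infty$ with $N$ finite, and $k\in\Z^2$,
\begin{gather}
\E_\rho|(W_M-W_N)_k|^2\lesssim\lambda^{-2}\log^n(2+\lambda),\qquad\lambda=N+\jb{k},\label{coef}\\
\E_\rho\|W_M-W_N\|_{H^{-\varepsilon}}^2\lesssim(1+N)^{-\varepsilon}.\label{sob}
\end{gather}
\end{lem}

\begin{proof}
Let $M$ be finite. The tuples contributing to $(W_M-W_N)_k$ have $\ell(\bk)=k$ and $\max_j\jb{k_j}>N$, so $\max_j\jb{k_j}\gtrsim\lambda$. The largest entry is determined by the others. Hence the tuples with $2^m\leq\max_j\jb{k_j}<2^{m+1}$ contribute $O(2^{-2m}(1+m)^{n-1})$ to \eqref{isometry}. Summing in $m$ gives \eqref{coef}. Its right side is $O((1+N)^{-\varepsilon}\jb{k}^{-2+3\varepsilon/2})$, which gives \eqref{sob}. The existence of $W_\infty$ and the case $M=\infty$ follow.
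\end{proof}

\begin{proof}[Proof of Proposition \ref{nelson}]
Almost sure convergence follows from \eqref{sob} and rules (d) and (e). From \eqref{sob} and (d), with $p$ a small power of $N$, we also get $c>0$ such that
\begin{equation}\label{tail}
\rho(|V_M-V_N|>1)\lesssim e^{-N^c},\qquad1\leq N\leq M\leq\infty .
\end{equation}
By scaling, $H_{r+1,r+1}(z;\sigma)\geq-C\sigma^{r+1}$. Hence $\rho(V_M<-C\sigma_N^{r+1}-1)\lesssim e^{-N^c}$ for all $M$ and $N$, the event being empty when $M\leq N$. Since $\sigma_N\lesssim\log(2+N)$, the functions $e^{-V_M}$ are bounded in every $L^p(\rho)$. They converge almost surely, and so they converge in every $L^p(\rho)$.
\end{proof}

In particular $Z_N\to Z\in(0,\infty)$, $\mu_N\to\mu$ in total variation, and rule (c) applies to $\mu$, to $\mu_N$ and to the marginals of a dominated solution. Splitting a Borel set $E$ according to whether $|V-V_N|\leq1$, and using \eqref{tail}, we also obtain
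\begin{equation}\label{transfer}
\mu(E)\lesssim\mu_N(E)+e^{-N^c/2}.
\end{equation}

\subsection{Stationary solutions}
Equation \eqref{trunc} is a Hamiltonian system on $\cV_N$, with Hamiltonian $\|\nabla u\|_2^2+V_N(u)$. The image of $\mu_N$ under $\Pi_N$ has Lebesgue density proportional to $\exp(-\|u\|_2^2-\|\nabla u\|_2^2-V_N(u))$. It is invariant under $\Phi^N_t$ by Liouville's theorem and the two conservation laws. Thus
\begin{equation}\label{UN}
U_N(t):=\Phi_t^N\Pi_N\phi,\qquad\phi\text{ distributed according to }\mu_N,
\end{equation}
has the same law for every $t$.

\begin{lem}\label{exist}
There is a dominated solution $U$ such that $U(t)$ has law $\mu$ for every $t$.
\end{lem}

\begin{proof}
By invariance, \eqref{sob}, hypercontractivity and Cauchy--Schwarz,
\[
\E\|U_N(t)\|_{H^{-1}}^2+\E\|\partial_tU_N(t)\|_{H^{-3}}^2\lesssim1 .
\]
The embedding $H^1([-T,T];H^{-3})\subset C([-T,T];H^{-4})$ is compact. So by Prokhorov's theorem a subsequence of $U_N$ converges in law in $C(\R;H^{-4})$ to some $U$. Each $U(t)$ has law $\mu$, because $\mu_N\to\mu$ in total variation and $\Pi_N\to\mathrm{Id}$ strongly.

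Fix $k$ and $t$. For $M\leq\infty$, with $F_\infty=F$, let
\[
\mathcal J_M(u)=\Big|e^{it|k|^2}u(t)_k-u(0)_k+i\int_0^te^{is|k|^2}F_M(u(s))_k\,ds\Big| .
\]
Let $M$ be finite and $N\geq\max(M,\jb{k})$. Then $\mathcal J_N(U_N)=0$, so invariance and \eqref{coef} give $\E\mathcal J_M(U_N)\lesssim|t|M^{-1/2}$. Since $\mathcal J_M$ is continuous and nonnegative, $\E\mathcal J_M(U)$ obeys the same bound. By \eqref{coef} again, so does $\E\mathcal J_\infty(U)$. As $M$ is arbitrary, $\mathcal J_\infty(U)=0$ almost surely. This holds for all $k$ and all rational $t$ at once, and then for all $t$ by continuity.
\end{proof}

\subsection{Linear estimates and a priori bounds}
For $f\in\cV_N$ the norm \eqref{star} satisfies
\begin{equation}\label{bern}
\|f\|_2\leq\|f\|_\infty\leq\|f\|_*\lesssim N\|f\|_2 .
\end{equation}
Bourgain's Strichartz estimate \cite{B93} states that for every $\varepsilon>0$,
\begin{equation}\label{strich}
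\|S(t)f\|_{L^4([0,1]\times\T^2)}\lesssim N^\varepsilon\|f\|_2,\qquad f\in\cV_N .
\end{equation}
Since $S(t)$ preserves $\|\cdot\|_*$, Duhamel's formula gives
\begin{equation}\label{freeze}
\|v(t+s)-S(s)v(t)\|_*\leq\int_t^{t+s}\|\cL v(t')\|_*\,dt',\qquad s\geq0,
\end{equation}
for every absolutely continuous $v$ with values in some $\cV_M$.

\begin{lem}\label{apriori}
Let $v=\Pi_MU$, where $U$ is a dominated solution and $M\leq N^2$, or let $v=U_N$ and $M=N$. Then for every interval $I$ of length at most $4T$,
\[
\int_I\|\cL v\|_*\,dt\lessapprox|I|,\qquad\sup_I\|v\|_*\lessapprox1,\qquad\|\partial_tv\|_{L^2(I\times\T^2)}\lessapprox M^2 .
\]
\end{lem}

\begin{proof}
Let $f$ be one of $\Pi_M\phi$, $\Pi_MF(\phi)$ and $\Pi_NF_N(\phi)$, where $\phi$ has law $\rho$. The law of $S(t)f(x)$ does not depend on $x$, so by \eqref{coef}
\[
\E|S(t)f(x)|^2=\E\|f\|_2^2\lesssim\Lambda^C .
\]
Thus $|S(t)f(x)|\lessapprox1$ by (d). The function $(t,x)\mapsto S(t)f(x)$ is a trigonometric polynomial of degree at most $N^4$ in each of three variables. By Bernstein's inequality, its supremum is at most twice its maximum on a fixed grid of $O(N^{12})$ points. So $\|f\|_*\lessapprox1$ by (b).

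By (c), together with domination or invariance, it follows that $\|v(t)\|_*+\|\cL v(t)\|_*\lessapprox1$ at each fixed time. Integration in time gives the first and third bounds. The second then follows from \eqref{freeze}.
\end{proof}

\section{Comparison with the truncated flow: \texorpdfstring{$L^2$}{L2} stability}\label{sec:comp}

\subsection{The averaged estimates}
For $0<h\leq1$ and $\phi,w\in\cV_N$, define
\begin{equation}\label{Qdef}
Q(\phi;w)=\int_0^h\!\!\int_{\T^2}W_N^{r+1,r-1}(S(t)\phi)\,\big(\overline{S(t)w}\big)^2\,dx\,dt .
\end{equation}
The next proposition concerns free waves only. It is proved in Section \ref{sec:multi}.

\begin{prop}\label{multi}
The following bounds hold uniformly in $\delta,h\in(0,1]$ and $1\leq K\leq N\leq M\leq N^2$.
\begin{enumerate}[(1)]
\item Under $\rho$,
\begin{equation}\label{multi1}
\Big\|\int_0^\delta S(-t)\Pi_N(F_M-F_N)(S(t)\phi)\,dt\Big\|_2\lessapprox N^{-1/2}.
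\end{equation}
\item There is a continuous function $\mathfrak a=\mathfrak a_{N,K,h}:\cV_N\to[0,\infty)$ such that $\mathfrak a(\Pi_N\phi)\lessapprox K^{-1/2}$ under $\rho$, and such that for all $\phi,w\in\cV_N$,
\begin{equation}\label{multi2}
|Q(\phi;w)|\leq\mathfrak a(\phi)\|w\|_2^2+Ch\big(\sigma_K^{1/2}+\|\Pi_K\phi\|_*\big)^{2r}\big(\|w\|_2+|(\phi,w)|\big)^2 .
\end{equation}
\end{enumerate}
\end{prop}

\subsection{The stability estimate}\label{sec:stab}
We now adopt the parameters \eqref{param}. This subsection is deterministic.

\begin{df}
An absolutely continuous function $v:[0,T]\to\cV_N$ is \emph{regular} if
\begin{equation}\label{regular}
\sup_{[0,T]}\|v\|_*\leq B,\qquad\int_{t_j}^{t_{j+1}}\|\cL v\|_*\,dt\leq Bh,\qquad\mathfrak a(v(t_j))\leq h
\end{equation}
for all $0\leq j<T/h$. The \emph{defect} of $v$ is
\[
R_v(t)=\int_0^tS(-s)\big(\cL v-\Pi_NF_N(v)\big)(s)\,ds .
\]
\end{df}

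\begin{prop}\label{stab}
Let $N$ be large in terms of $r$, $T$ and $A$. Let $0<\eta\leq N^{-1/5}$, and let $v$ be regular, with
\begin{equation}\label{low}
\sup_{[0,T]}\|\Pi_Kv\|_*\leq\Lambda^{1/(4r)},\qquad\sup_{[0,T]}\|R_v\|_2\leq\eta .
\end{equation}
Let $u(t)=\Phi^N_tu(0)$. Suppose that $\|u(0)-v(0)\|_2\leq\eta$, and that $\|u(t)\|_*\leq2B$ on $[0,T']$ for some $T'\in(0,T]$. Then
\[
\sup_{[0,T']}\|u-v\|_2\leq N^{1/30}\eta .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the masses.} Put $\tilde v=S(-t)v$, so that $\|\partial_t\tilde v\|_2=\|\cL v\|_2$. Since $(F_N(v),v)$ is real, $\partial_t\|v\|_2^2=2\operatorname{Im}(\partial_tR_v,\tilde v)$. Integrating by parts and using \eqref{regular}, we get
\[
\big|\|v(t)\|_2^2-\|v(0)\|_2^2\big|\leq2(1+T)B\eta .
\]
The mass of $u$ is constant and differs from $\|v(0)\|_2^2$ by at most $3B\eta$. Hence
\begin{equation}\label{mass}
\big|\|u(t)\|_2^2-\|v(t)\|_2^2\big|\lesssim B\eta,\qquad0\leq t\leq T .
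\end{equation}

\emph{Step 2: the phases.} For $t_j\leq T'$, let $\zeta_j$ minimize $\|\zeta u(t_j)-v(t_j)\|_2$ over $|\zeta|=1$. Set
\[
d_j=\max\big(\|\zeta_ju(t_j)-v(t_j)\|_2,\ \eta/h\big).
\]
Fix $j$ with $t_j<T'$, and assume that $d:=d_j\leq N^{-1/10}$. For $0\leq s\leq\min(h,T'-t_j)$ put
\[
w(s)=\zeta_ju(t_j+s)-v(t_j+s),\qquad f=w(0),\qquad\phi=v(t_j).
\]
By minimality $(\zeta_ju(t_j),\phi)$ is real, and so is $(f,\phi)$. Therefore \eqref{mass} gives
\[
2(f,\phi)=\|u(t_j)\|_2^2-\|\phi\|_2^2-\|f\|_2^2=O(Bhd+d^2).
\]
For large $N$ this implies
\begin{equation}\label{orth}
|(f,\phi)|\leq d .
\end{equation}

\emph{Step 3: one time step.} Let $P(z)=H_{r+1,r}(z;\sigma_N)$, and write $P'$, $P''$ for its derivatives as a map of $\R^2$. For large $N$,
\begin{equation}\label{Pbound}
|P'(z)|+B|P''(z)|\leq L\qquad\text{when }|z|\leq4B .
\end{equation}
The function $\zeta_ju$ also solves the truncated equation. So, with $v$ evaluated at time $t_j+s'$,
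\begin{equation}\label{duhamel}
S(-s)w(s)-f=-i\int_0^sS(-s')\Pi_N\big[P(v+w)-P(v)\big]\,ds'+iS(t_j)\big[R_v(t_j+s)-R_v(t_j)\big].
\end{equation}
The last term has $L^2$ norm at most $2\eta\leq2hd$. Put $y(s)=S(s)f$. Since $|P(v+w)-P(v)|\leq L|w|$ and $Lh=L^{-1}$ is small, \eqref{duhamel} yields
\begin{equation}\label{crude}
\|w(s)\|_2\leq2d,\qquad\|w(s)-y(s)\|_2\leq4Lhd .
\end{equation}

Suppose now that $t_{j+1}\leq T'$, and put $z(s)=S(s)\phi$. We have $|y|\leq3B$ and $|z|\leq B$. By \eqref{freeze} and \eqref{regular} we also have $|v-z|\leq Bh$. Hence \eqref{Pbound} gives, pointwise,
\begin{align*}
|P(v+w)-P(v)-P'(z)y|&\leq|P(v+w)-P(v+y)|+|P(v+y)-P(v)-P'(v)y|\\
&\qquad+|(P'(v)-P'(z))y|\\
&\leq L\big(|w-y|+|y|^2+h|y|\big).
\end{align*}
By \eqref{crude}, and \eqref{strich} with $\varepsilon=1/40$, the norm of the last line in $L^1([0,h];L^2)$ is
\[
\lesssim L^2h^2d+LN^{1/20}d^2+Lh^2d\lesssim hd .
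\]
Here we used $L^2h=1$ and $d\leq N^{-1/10}$. Next, differentiating \eqref{hermite} gives
\[
P'(z)y=(r+1)W_N^{r,r}(z)\,y+rW_N^{r+1,r-1}(z)\,\bar y,
\]
and $W_N^{r,r}$ is real. Let $X=S(-h)w(h)-f$. Taking the inner product of \eqref{duhamel} with $f$, we find
\[
\operatorname{Re}(X,f)=\operatorname{Im}\int_0^h(P'(z)y,y)\,ds+O(hd^2)=r\operatorname{Im}Q(\phi;f)+O(hd^2).
\]
Since $K$ is a power of $\Lambda$, we have $\sigma_K^{1/2}\leq\Lambda^{1/(4r)}$ for large $N$. So \eqref{multi2}, combined with \eqref{regular}, \eqref{low} and \eqref{orth}, gives $|Q(\phi;f)|\lesssim h\Lambda^{1/2}d^2$. Also $\|X\|_2^2\leq16hd^2$ by \eqref{crude}. Thus
\[
\|w(h)\|_2^2=\|f\|_2^2+2\operatorname{Re}(X,f)+\|X\|_2^2\leq(1+Ch\Lambda^{1/2})d^2 .
\]
By the minimality of $\zeta_{j+1}$, we conclude that
\begin{equation}\label{step}
d_{j+1}\leq(1+Ch\Lambda^{1/2})d_j .
\end{equation}

\emph{Step 4: iteration.} We have $d_0=\eta/h$. Put $d_*=e^{CT\Lambda^{1/2}}\eta/h$, which is at most $N^{-1/10}$ for large $N$. By induction, \eqref{step} gives $d_j\leq d_*$ whenever $t_j\leq T'$. In particular the assumption made in Step 2 always holds.

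It remains to remove the phases. By \eqref{crude}, both $\zeta_ju(t_{j+1})$ and $\zeta_{j+1}u(t_{j+1})$ lie within $2d_*$ of $v(t_{j+1})$. Hence $|\zeta_{j+1}-\zeta_j|\,\|u\|_2\leq4d_*$, and similarly $|\zeta_0-1|\,\|u\|_2\leq2\eta$. There are at most $T/h$ steps. So for $t\in[t_j,t_{j+1}]\cap[0,T']$,
\[
\|u(t)-v(t)\|_2\leq|\zeta_j-1|\,\|u\|_2+2d_*\lesssim h^{-2}e^{CT\Lambda^{1/2}}\eta .
\]
The factor multiplying $\eta$ is $N^{o(1)}$, which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{compare}: reduction to the averaged estimates}\label{sec:reduce}
We first show that the projection of a dominated solution has a small defect.

\begin{lem}\label{defect}
If $U$ is a dominated solution and $v=\Pi_NU$, then $\sup_{[0,T]}\|R_v\|_2\lessapprox N^{-1/4}$.
\end{lem}

\begin{proof}
Let $M=N^2$, $\delta=N^{-1/4}$ and $G=\Pi_N(F_M-F_N)$. Then
\[
\cL v-\Pi_NF_N(v)=\Pi_N(F-F_M)(U)+G(U).
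\]
By \eqref{coef}, (d) and (c), the first term has $L^2$ norm $\lessapprox N/M=N^{-1}$ at each time. Its contribution is therefore acceptable.

For the second term, apply Lemma \ref{apriori} and \eqref{freeze} to $\Pi_NU$ and to $\Pi_MU$. The functions $F_N$ and $F_M$ are polynomials in these projections, with coefficients $O(\Lambda^r)$. So for fixed $t$ and $0\leq s\leq\delta$,
\[
\|G(U(t+s))\|_2\lessapprox1,\qquad\|G(U(t+s))-G(S(s)U(t))\|_2\lessapprox\delta .
\]
By (c), the bound \eqref{multi1} holds with $\phi=U(t)$. Therefore
\[
X_t:=\Big\|\int_0^\delta S(-s)G(U(t+s))\,ds\Big\|_2\lessapprox N^{-1/2}+\delta^2,\qquad
Y_t:=\int_0^\delta\|G(U(t+s))\|_2\,ds\lessapprox\delta .
\]
The contribution of $G(U)$ to $\sup\|R_v\|_2$ is at most $\sum_tX_t+\max_tY_t$, where $t$ runs over $\delta\Z\cap[0,T]$. This is $\lessapprox\delta^{-1}N^{-1/2}+\delta=2N^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
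It suffices to treat a fixed positive integer $T$ and a fixed $\varepsilon\in(0,1)$. The translates $U(\tau+\cdot)$ and the reflection $\overline{U(-\,\cdot)}$ are dominated solutions with the same constant $C_U$. Moreover $\Phi^N_{-t}\phi=\overline{\Phi_t^N\bar\phi}$. So in \eqref{rate} we may restrict to $t\geq0$.

Let $\Gamma_N=N^{-10}\Z\cap[-T,T]$. By Lemma \ref{apriori} and (e), almost surely, for all large $N$,
\begin{equation}\label{asbound}
\|\Pi_NU(t)\|_*\leq\Lambda^C,\qquad\|\Pi_NU(t)-\Pi_NU(t')\|_2\leq N^3|t-t'|^{1/2}\qquad(|t|,|t'|\leq2T).
\end{equation}

\emph{Step 1: proof of (1).} By \eqref{sob} and rules (c)--(e), almost surely, for all large $N$,
\[
\|(F_M-F_N)(U(\tau))\|_{H^{-\varepsilon}}\leq N^{-\varepsilon/3}\qquad(\tau\in\Gamma_N,\ N\leq M\leq2N).
\]
If $|t|\leq T$ and $|t-\tau|\leq N^{-10}$, then \eqref{asbound} gives $\|F_M(U(t))-F_M(U(\tau))\|_2\leq N^{-1}$ for $N\leq M\leq2N$. Using \eqref{asbound} once more, we obtain
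\[
\sup_{|t|\leq T}\Big(\|(F_M-F_N)(U(t))\|_{H^{-\varepsilon}}+\|(\Pi_M-\Pi_N)U(t)\|_{H^{-\varepsilon}}\Big)\lesssim N^{-\varepsilon/3}\qquad(N\leq M\leq2N).
\]
Summing over dyadic scales shows that $F_N(U)$ and $\Pi_NU$ are Cauchy in $C([-T,T];H^{-\varepsilon})$. This proves (1).

\emph{Step 2: starting times on the grid.} For $|s|\leq T$ and $0\leq t\leq T$, put
\[
v^s(t)=\Pi_NU(s+t),\qquad u^s(t)=\Phi_t^N\Pi_NU(s).
\]
Let $v$ be either $v^\tau$, with $\tau\in\Gamma_N$, or the process $U_N$ in \eqref{UN}. By Lemma \ref{apriori}, Proposition \ref{multi}(2) and (c), the three quantities in \eqref{regular} are $\lessapprox1$, $\lessapprox h$ and $\lessapprox K^{-1/2}$. The exponents in these bounds do not depend on $h$ or $K$. By (e) we can therefore fix $A$ so that, with overwhelming probability, the three quantities are at most $B$, $Bh$ and $BK^{-1/2}\leq h$ for all $j$. Thus $v^\tau$ and $U_N$ are regular with overwhelming probability.

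The statement about $U_N$ says that the set of $\phi$ for which $t\mapsto\Phi^N_t\Pi_N\phi$ is not regular has $\mu_N$-measure $O(N^{-m})$ for every $m$. By \eqref{transfer} and domination, $u^\tau$ is then also regular with overwhelming probability. Together with Lemma \ref{defect}, this shows that almost surely, for all large $N$ and all $\tau\in\Gamma_N$,
\[
u^\tau\text{ and }v^\tau\text{ are regular},\qquad\sup_{[0,T]}\|R_{v^\tau}\|_2\leq N^{-1/5}.
\]
The first bound in \eqref{asbound}, with $K$ in place of $N$, gives for large $N$
\begin{equation}\label{lowv}
\sup_{[0,T]}\|\Pi_Kv^\tau\|_*\leq\lceil\log K\rceil^C\leq\tfrac12\Lambda^{1/(4r)} .
\end{equation}
So Proposition \ref{stab} applies with $u=u^\tau$, $v=v^\tau$ and $\eta=N^{-1/5}$, and
\begin{equation}\label{grid}
\sup_{[0,T]}\|u^\tau-v^\tau\|_2\leq N^{-1/6}\qquad(\tau\in\Gamma_N).
\end{equation}

\emph{Step 3: all starting times.} This step uses no further probability. Given $|s|\leq T$, choose $\tau\in\Gamma_N$ with $|s-\tau|\leq N^{-10}$. By \eqref{asbound},
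\begin{equation}\label{near}
\sup_{[0,T]}\|v^s-v^\tau\|_2\leq N^{-2},\qquad\text{and in particular}\qquad\|u^s(0)-u^\tau(0)\|_2\leq N^{-2}.
\end{equation}
We apply Proposition \ref{stab} again, now with $v=u^\tau$, $u=u^s$ and $\eta=N^{-2}$. The function $u^\tau$ is regular and has zero defect. It satisfies \eqref{low} by \eqref{lowv}, because \eqref{bern} and \eqref{grid} give $\|\Pi_K(u^\tau-v^\tau)\|_*\lesssim KN^{-1/6}$.

By \eqref{near} and \eqref{bern}, $\|u^s(0)\|_*<2B$. Let $T'\in(0,T]$ be maximal such that $\|u^s\|_*\leq2B$ on $[0,T']$. On this interval the proposition gives $\|u^s-u^\tau\|_2\leq N^{-2+1/30}$, so $\|u^s\|_*\leq B+1<2B$ by \eqref{bern}. By continuity, $T'=T$. Combining this bound with \eqref{grid} and \eqref{near}, we get
\[
\sup_{[0,T]}\|u^s-v^s\|_2\leq N^{-2+1/30}+N^{-1/6}+N^{-2}\leq2N^{-1/6}.\qedhere
\]
\end{proof}

\section{Random matrix and counting estimates}\label{sec:tools}

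\subsection{A random matrix estimate}
We use the noncommutative Khintchine inequality of Lust-Piquard \cite{LP} in the following form. Let $X_i$ be finitely many fixed complex matrices of the same shape, with at most $\nu$ rows and $\nu$ columns. Let $g_i$ be independent standard complex Gaussians. Then for $p\geq2$,
\begin{equation}\label{nck}
\Big(\E\Big\|\sum_ig_iX_i\Big\|_{\op}^p\Big)^{1/p}\lesssim(p+\log\nu)^{1/2}\Big(\Big\|\sum_iX_iX_i^*\Big\|_{\op}^{1/2}+\Big\|\sum_iX_i^*X_i\Big\|_{\op}^{1/2}\Big).
\end{equation}
This follows by integrating the tail bound of \cite[Theorem 1.5]{Tr}, applied to the real and imaginary parts of the $g_i$. The two terms on the right are the operator norms of the block row and the block column formed by the $X_i$.

The next lemma is a version of the random tensor estimate of \cite{DNY22}. The proof by decoupling and iterating \eqref{nck} is known; see \cite{HP,BLNH} and, in the present setting, Kaneshiro \cite{Ka}.

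\begin{lem}\label{matrix}
Let $c$ be a function on $D_N\times D_N\times D_N^n$. For $J\subset\{1,\dots,n\}$, let $\|c\|_J$ be the operator norm of the matrix with entries $c(k,k',\bk)\prod_j\jb{k_j}^{-1}$, whose rows are indexed by $(k,(k_j)_{j\in J})$ and whose columns are indexed by $(k',(k_j)_{j\notin J})$. Then, under $\rho$,
\[
\Big\|\Big(\sum_{\bk}c(k,k',\bk)[\phi]_{\bk}\Big)_{k,k'}\Big\|_{\op}\lessapprox\max_J\|c\|_J .
\]
\end{lem}

\begin{proof}
Write $\phi=n^{-1/2}(\phi^{(1)}+\dots+\phi^{(n)})$, where the $\phi^{(j)}$ are independent with law $\rho$. Then $\E[\phi^{(j)}_k\mid\phi]=n^{-1/2}\phi_k$. A product of independent centered Gaussians equals its Wick product. The conditional expectation of a Wick product is the Wick product of the conditional expectations \cite[Theorem 4.9]{Ja}. Hence
\[
[\phi]_{\bk}=n^{n/2}\,\E\Big[\prod_j\big(\phi^{(j)}_{k_j}\big)^{\iota_j}\Bigm|\phi\Big].
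\]
By Jensen's inequality we may therefore replace $[\phi]_{\bk}$ by $\prod_j\jb{k_j}^{-1}g^{(j)}_{k_j}$, where all the $g^{(j)}_k$ are independent standard complex Gaussians.

Apply \eqref{nck} to $g^{(n)}$, with the other families fixed. This gives two matrices of the same form, with $n-1$ Gaussian factors. In one of them $k_n$ has joined the row index, and in the other it has joined the column index. After $n$ such steps we reach the $2^n$ matrices in the statement. All dimensions are $N^{O(1)}$, so each step costs a factor $O((p+\Lambda)^{1/2})$.
\end{proof}

\subsection{A counting estimate}

\begin{lem}\label{count}
Let $K\geq1$, $\iota\in\{\pm\}$, $\xi\in\Z^2$ and $\alpha\in\Z$. If $\iota=+$, assume that $\xi\neq0$. Then, with an absolute constant,
\[
\sum_{m\in\Z^2,\ \jb{m}>K}\jb{m}^{-2}\big\langle|\iota m+\xi|^2-\iota|m|^2+\alpha\big\rangle^{-2}\lesssim K^{-1}.
\]
\end{lem}

\begin{proof}
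Write $m=(m_1,m_2)$, and let $\omega(m)$ be the integer in the second bracket. Up to an additive constant, $\omega(m)$ is $2m\cdot\xi$ if $\iota=+$, and $2|m|^2-2m\cdot\xi$ if $\iota=-$. After exchanging the coordinates if necessary, $\omega$ is, for each $m_1$, a nonconstant polynomial in $m_2$ of degree at most two. It takes each value at most twice, so $\sum_{m_2}\jb{\omega(m)}^{-2}\lesssim1$. Since $\jb{m}^{-2}\leq2(K^2+m_1^2)^{-1}$ in the sum, summation in $m_1$ finishes the proof.
\end{proof}

\section{Proof of the averaged estimates}\label{sec:multi}
We now prove Proposition \ref{multi}. For $0<h\leq1$ let $\psi_h(\omega)=\int_0^he^{i\omega t}\,dt$. We use only the bound $|\psi_h(\omega)|\lesssim\jb{\omega}^{-1}$, which is uniform in $h$.

\subsection{The truncation error}
Take $(a,b)=(r+1,r)$ and $n=2r+1$. By \eqref{expand}, for $k\in D_N$ the $k$-th Fourier coefficient of the integral in \eqref{multi1} is
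\[
\sum_{\bk\in D_M^n\setminus D_N^n,\ \ell(\bk)=k}\psi_\delta\big(|k|^2-q(\bk)\big)[\phi]_{\bk}.
\]
By \eqref{isometry}, the second moment of the left side of \eqref{multi1} is
\[
\lesssim\sum_{j=1}^n\ \sum_{\substack{\bk\in D_M^n\\ \jb{k_j}>N,\ \ell(\bk)\in D_N}}\big\langle|\ell(\bk)|^2-q(\bk)\big\rangle^{-2}\prod_i\jb{k_i}^{-2}.
\]
Fix $j$ and the entries $k_i$ with $i\neq j$, and write $\ell(\bk)=\iota_jk_j+\xi$. If $\xi=0$, the sum in $k_j$ is empty. Otherwise Lemma \ref{count} bounds it by $CN^{-1}$. Summing over the other entries, we find that the second moment is $O(N^{-1}\sigma_M^{2r})$. Rule (d) now gives \eqref{multi1}.

\subsection{The quadratic form}
Take $(a,b)=(r+1,r-1)$ and $n=2r$. Let $\mathcal T$ be the set of $(k,k',\bk)\in D_N\times D_N\times D_N^n$ with $k+k'=\ell(\bk)$, and put $\Omega=|k|^2+|k'|^2-q(\bk)$. For a function $\chi$ on $\mathcal T$, define
\[
Q[\chi]=\sum_{\mathcal T}\chi(k,k',\bk)\,\psi_h(\Omega)\,[\phi]_{\bk}\,\overline{w_k}\,\overline{w_{k'}} .
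\]
By \eqref{expand}, $Q(\phi;w)=Q[1]$. Call $k_j$ \emph{high} if $\jb{k_j}>K$, and let $\mathcal H$ be the set of $j$ for which $k_j$ is high. With $i$ and $j$ ranging over $\{1,\dots,r+1\}$, the indices of sign $+$, set
\[
\chi_0=\one_{\mathcal H=\emptyset},\qquad
\chi_1=\sum_j\one_{\mathcal H=\{j\}}(\one_{k_j=k}+\one_{k_j=k'}),\qquad
\chi_2=\sum_{i\neq j}\one_{\mathcal H=\{i,j\}}\one_{k_i=k}\one_{k_j=k'},
\]
and $\chi_3=1-\chi_0-\chi_1-\chi_2$.

\subsubsection{The explicit terms}
On the supports of $\chi_1$ and $\chi_2$, the high factors in $[\phi]_{\bk}$ all have sign $+$, and they are independent of the other factors. All contractions in \eqref{wickdef} that involve them vanish, so they factor out of the Wick product. They also cancel against $k$ or $k'$, both in $\Omega$ and in the relation $k+k'=\ell(\bk)$. With $\beta=(\phi-\Pi_K\phi,w)$, formula \eqref{expand} therefore gives
\begin{align*}
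Q[\chi_0]&=\int_0^h\!\!\int_{\T^2}W_K^{r+1,r-1}(S(t)\phi)\big(\overline{S(t)w}\big)^2\,dx\,dt,\\
Q[\chi_1]&=2(r+1)\,\beta\int_0^h\!\!\int_{\T^2}W_K^{r,r-1}(S(t)\phi)\,\overline{S(t)w}\,dx\,dt,\\
Q[\chi_2]&=r(r+1)\,\beta^2\int_0^h\!\!\int_{\T^2}W_K^{r-1,r-1}(S(t)\phi)\,dx\,dt .
\end{align*}
Let $\gamma=\sigma_K^{1/2}+\|\Pi_K\phi\|_*\geq1$. The three Wick powers above are pointwise $O(\gamma^{2r})$, $O(\gamma^{2r-1})$ and $O(\gamma^{2r-2})$. Moreover $|\beta|\leq\gamma(\|w\|_2+|(\phi,w)|)$. So these three terms are bounded by the second term on the right of \eqref{multi2}.

\subsubsection{The remaining matrix}
Let $\mathfrak a(\phi)$ be the operator norm of the matrix
\[
\Big(\sum_{\bk:\,(k,k',\bk)\in\mathcal T}\chi_3\,\psi_h(\Omega)\,[\phi]_{\bk}\Big)_{k,k'\in D_N}.
\]
Then $|Q[\chi_3]|\leq\mathfrak a(\phi)\|w\|_2^2$, which proves \eqref{multi2}. It remains to show that $\mathfrak a\lessapprox K^{-1/2}$.

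For $1\leq j\leq n$, let $\mathcal T_j$ be the part of $\mathcal T$ where $k_j$ is high and at least one of the following holds:
\begin{enumerate}[(I)]
\item $\iota_j=-$, or $k_j\notin\{k,k'\}$;
\item $k_j=k_i$ for some $i\neq j$, or $k_j=k=k'$.
\end{enumerate}
Consider a point of $\mathcal T$ outside all the $\mathcal T_j$. Either it has no high entry, or $k\neq k'$ and its high entries have sign $+$ and are distinct elements of $\{k,k'\}$. In both cases $\chi_0+\chi_1+\chi_2=1$ at that point. So $\chi_3$ is bounded and supported in $\bigcup_j\mathcal T_j$, and we can write
\[
\chi_3\,\psi_h(\Omega)=\sum_{j=1}^nc_j,\qquad|c_j|\lesssim\jb{\Omega}^{-1}\one_{\mathcal T_j}.
\]
We extend $c_j$ by zero outside $\mathcal T$. By Lemma \ref{matrix}, it suffices to prove that for all $j$ and $J$,
\begin{equation}\label{flat}
\|c_j\|_J^2\lesssim\sigma_N^{n-1}K^{-1}.
\end{equation}

The bound on $|c_j|$ is symmetric in $k$ and $k'$, so after a transposition we may assume that $j\in J$. Let $x=x(k,(k_i)_{i\in J})$ and $y=y(k',(k_i)_{i\notin J})$ be unit vectors in $\ell^2$. By Cauchy--Schwarz,
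\[
\Big|\sum_{\mathcal T}c_j\,x\,y\prod_i\jb{k_i}^{-1}\Big|^2\lesssim
\Big(\sum_{\mathcal T}|x|^2\prod_{i\notin J}\jb{k_i}^{-2}\Big)\Big(\sum_{\mathcal T_j}|y|^2\jb{\Omega}^{-2}\prod_{i\in J}\jb{k_i}^{-2}\Big).
\]
In the first factor $k'$ is determined by the other variables, so this factor is at most $\sigma_N^{n-|J|}$.

In the second factor, fix $k'$ and all $k_i$ with $i\neq j$. Then $y$ is fixed, and
\[
k=\iota_jk_j+\xi,\qquad\Omega=|\iota_jk_j+\xi|^2-\iota_j|k_j|^2+\alpha
\]
for a fixed $\xi\in\Z^2$ and a fixed $\alpha\in\Z$. If (I) occurs, then $\iota_j=-$ or $\xi\neq0$. By Lemma \ref{count}, the sum of $\jb{k_j}^{-2}\jb{\Omega}^{-2}$ over the corresponding $k_j$ is $O(K^{-1})$. Condition (II) allows at most $n$ values of $k_j$, and each contributes at most $K^{-2}$. Summing over the remaining variables, we bound the second factor by $CK^{-1}\sigma_N^{|J|-1}$. This proves \eqref{flat}, and with it Proposition \ref{multi}. \qed

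\section{The global flow and invariance of the measure}\label{sec:flow}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma$ be the set of $\phi\in\cV$ for which there is $u\in C(\R;H^{0-})$ with $u(0)=\phi$ such that
\begin{enumerate}[(i)]
\item $\Phi_t^N\Pi_Nu(s)\to u(s+t)$ in $H^{0-}$, locally uniformly in $(s,t)\in\R^2$;
\item $F_N(u(t))$ converges in $H^{0-}$, locally uniformly in $t\in\R$;
\item $(i\partial_t+\Delta)u=F(u)$ in the sense of distributions.
\end{enumerate}
By (i) with $s=0$, the function $u$ is the limit of the solutions of \eqref{trunc}. It is therefore determined by $\phi$, and we put $\Phi_t\phi=u(t)$. By (ii), $F$ is well defined on $\Sigma$.

\emph{Measurability.} The spaces $C(\R;H^{0-})$ and $C(\R^2;H^{0-})$ are Polish. A sequence of Borel maps into a Polish space converges on a Borel set, and its limit is a Borel map there. So the truncated solutions converge in $C(\R;H^{0-})$ on a Borel set of data $\phi$, and their limit $u$ is a Borel function of $\phi$. For the same reason, (i) and (ii) are Borel conditions on $u$. Condition (iii) can be checked on countably many test functions. Hence $\Sigma$ and the maps $\Phi_t$ are Borel.

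\emph{The group law.} Conditions (i)--(iii) are preserved by time translation. So if $\phi\in\Sigma$, then $u(s)\in\Sigma$ for every $s$, with trajectory $u(s+\cdot)$. Thus $\Phi_s$ maps $\Sigma$ to itself and $\Phi_t\Phi_s=\Phi_{t+s}$. Clearly $\Phi_0=\mathrm{Id}$.

\emph{Full measure and invariance.} Let $U$ be the solution in Lemma \ref{exist}. By Theorem \ref{compare}, almost every path of $U$ lies in $C(\R;H^{0-})$ and satisfies (i)--(iii). Hence, almost surely, $U(0)\in\Sigma$ and $U(t)=\Phi_tU(0)$ for all $t$. Since $U(0)$ has law $\mu$, we get $\mu(\Sigma)=1$. Finally, if $E\subset\Sigma$ is Borel, then so is $\Phi_tE=\Phi_{-t}^{-1}(E)$, and
\[
\mu(\Phi_tE)=\Pb\big(\Phi_{-t}U(0)\in E\big)=\Pb\big(U(-t)\in E\big)=\mu(E).\qedhere
\]
\end{proof}

\end{document}
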